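\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem*{rem}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Trace}{Trace}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dft}{def}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{{\bf 1}}
\newcommand{\ot}{\otimes}
\newcommand{\A}{{\cal A}}
\newcommand{\F}{{\cal F}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bM}{{\bf M}}

\title{\bf Trivial central sequence algebras and\\ non-uniqueness of hyperfinite $A_\infty$ subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
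First, we deform biunitary connections by a free Brownian motion and obtain approximate connections with a uniform spectral gap. Next, we take infinite products of them and prove the following. Every commuting square subfactor with index larger than 4 and Temperley--Lieb--Jones standard invariant shares this invariant with continuum many pairwise non-isomorphic hyperfinite subfactors $N\subset M$, all satisfying $N^\omega\cap M'={\bf C}$. In particular, the classification of irreducible hyperfinite subfactors by standard invariants already fails at Ocneanu's index $4.026\ldots$.
\end{abstract}

\section{Introduction}

A basic question in the theory founded by V. F. R. Jones \cite{J2} is how far a hyperfinite subfactor is determined by its standard invariant. Central sequences have been part of this question from the start, as the case of groups shows.

Let ${\cal R}$ be the hyperfinite II$_1$ factor, $G$ a countable group and $\omega$ a free ultrafilter on ${\bf N}$. If $G$ is amenable, its outer actions on ${\cal R}$ are all cocycle conjugate, by A. Ocneanu \cite{O}. If it is not, Jones \cite{J1} distinguished two actions by the algebra ${\cal R}_\omega^G$ of fixed central sequences, which is trivial for the Bernoulli shift. For a subfactor $N\subset M$, the role of ${\cal R}_\omega^G$ is played by the smaller algebra of the central sequence subfactor
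$$N^\omega\cap M'\subset M^\omega\cap M'.$$
K. Kawamuro \cite{K} characterized strong amenability by a double commutant property of the larger algebra. She also discussed an example of index 6, due to Jones, in which the smaller algebra is trivial. The counterpart of Ocneanu's theorem is the following \cite{P}.

\medskip\noindent
{\bf Theorem (Popa)} A hyperfinite subfactor with strongly amenable standard invariant is determined up to isomorphism by that invariant. This covers all irreducible subfactors of index at most 4.
\medskip

In the converse direction, D. Bisch, R. Nicoara and S. Popa \cite{BNP} found continuum many irreducible hyperfinite subfactors of index 6 with one standard invariant. A. Brothier and S. Vaes \cite{BV} found unclassifiably many. Both constructions use group actions.

For irreducible subfactors with index in $(4,5]$, the only infinite depth standard invariant is the Temperley--Lieb--Jones (TLJ) one, with principal graph $A_\infty$ \cite{JMS}. Whether a hyperfinite subfactor with this invariant is unique is asked in the introduction of \cite{BV}.

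Such subfactors are obtained by iterating the basic construction on a non-degenerate commuting square of finite dimensional algebras with connected inclusion graphs. We call the result a {\it commuting square subfactor}. The TLJ invariant occurs for
\begin{itemize}
\item Ocneanu's square on the graph $E_{10}$ (see \cite{Sc}), whose index $4.026\ldots$ is the smallest known index above 4 of an irreducible hyperfinite subfactor;
\item every irreducible commuting square subfactor with index in $(4,(5+\sqrt{13})/2)$, by a theorem of Haagerup (see \cite{JMS});
\item examples of Haagerup--Schou and Bisch--C\'aceres at every index in $(4,5]$ where a finite depth subfactor exists, and at $3+\sqrt5$ \cite{BC};
\item many Hadamard matrices \cite{BN}.
\end{itemize}
We show that uniqueness fails in all these cases.

\begin{thm}\label{main}
Let $\lambda>4$ be the index of a commuting square subfactor with TLJ standard invariant. Then there are continuum many pairwise non-isomorphic irreducible hyperfinite subfactors $N\subset M$ with index $\lambda$, TLJ standard invariant and $N^\omega\cap M'={\bf C}$.
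\end{thm}

Together with Popa's theorem and \cite{JMS}, this gives a converse in the range of small index.

\begin{cor}
An irreducible commuting square subfactor of index at most $5$ is determined among hyperfinite subfactors by its standard invariant if and only if that invariant is amenable.
\end{cor}

Nothing is assumed about the graph of the square. It may be a tree without symmetries, like $E_{10}$, so there is no group of which we could take a Bernoulli shift, and no parameter in the connection which we could randomize.

In the first half of the paper we construct a deformation nevertheless. Linearizing the biunitarity condition gives an equation $\Theta\xi=-\xi$, where $\Theta$ is a rotation. Since $\Theta$ acts asymptotically as a shift, there are approximate solutions $\xi$ which are semicircular. The main point is that they survive when the connection is itself only approximately biunitary, with constants independent of the quality of the approximation. So we can follow them for a fixed time, keeping the biunitarity defect as small as we wish.

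In the second half we realize this deformation by random matrices and show that it creates a uniform spectral gap. The subfactors are infinite products of the resulting connections, and the gap forces an isomorphism to remember their dimensions.

Several ideas come from elsewhere. The shift behaviour of $\Theta$ is a planar version of Vergnioux's analysis of quantum Cayley trees \cite{V}, and Lemma \ref{drift} is related to the non-inner amenability in \cite{VV}. Deformations by free stochastic equations appear in \cite{D}, and random quantum expanders in \cite{H}. Lemma \ref{random} uses concentration in the manner of \cite{HJNS}. The final separability argument is of the kind introduced by Connes and Popa.

\section{Preliminaries}

We fix a finite connected bipartite graph $\Lambda$ with vertex set $V$ and norm $\delta=q+q^{-1}>2$, $0<q<1$. Let $\mu$ be its Perron--Frobenius vector, with $\sum_v\mu_v^2=1$. The letter $C$ denotes constants depending only on $\Lambda$. We collect the notation and some standard facts (see \cite{EK}, \cite{J3}).

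(1) A {\it space} is a finite dimensional Hilbert space $Y=\bigoplus_{v,w\in V}Y_{vw}$. Morphisms preserve the grading. The product is $(YZ)_{vw}=\bigoplus_{v'}Y_{vv'}\ot Z_{v'w}$, with unit $\one$. For $F:YZ\to Y'Z$ we put
$$\Tr^r_Z(F)_{vw}=\sum_{w'}\frac{\mu_{w'}}{\mu_w}({\rm id}\ot\Trace_{Z_{ww'}})(F),$$
and we define $\Tr^l$ symmetrically. Both preserve $\Tr(F)=\sum\mu_v\mu_w\Trace(F_{vw})$, and we set $\|F\|_2^2=\Tr(F^*F)$. Every space $Y$ has a dual $\bar Y$, whose cups and caps implement these partial traces. Bending an outermost strand preserves $\|\cdot\|_2$. We often omit identity strands from formulas.

(2) Let $X_{vw}$ have the edges between $v$ and $w$ as an orthonormal basis. Then $X$ is self-dual, with cup $R:\one\to XX$ and $R^*R=\delta$. A {\it TL morphism} is a linear combination of Temperley--Lieb diagrams, whose coefficients may depend on the parity of the vertex. Let $X_n\subset X^n$ be the range of the Jones--Wenzl projection $f_n$, and $d_n=\Tr f_n$. We have $X_nX\cong X_{n+1}\oplus X_{n-1}$ and $d_{n+1}\ge d_n+1$, and $d_n/d_{n+1}$ increases to $q$ exponentially fast. A TL morphism $X_m\to X_n$ is zero if $m\neq n$, and is a scalar on each parity if $m=n$.

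(3) A {\it connection} is a space $H\neq0$, with $H_{vw}=0$ for $v,w$ of different parity, together with a unitary $u=u_H:XH\to HX$. The matrix $(\dim H_{vw})$ commutes with the adjacency matrix, so both partial traces of $1_H$ equal a scalar $d(H)$. {\it Whenever we take a trace over the space of a connection, we divide by this scalar.} Let $u^{[k]}:X^kH\to HX^k$ be the product of $k$ copies of $u$. For $z:YH\to Y'H$ put
$$\rho_u(z)=(1_{Y'}\ot u^*)(z\ot1_X)(1_Y\ot u):YXH\to Y'XH.$$
The {\it defect} of $u$ is
$$\Delta_H=u^{[2]}(R\ot1_H)-1_H\ot R,\qquad \dft(u)=\|\Delta_H\|_2.$$
For $G:XH\to HX$ let $G^\sharp=(R^*\ot1)(1_X\ot G^*\ot1_X)(1\ot R)$. Then
\begin{equation}\label{sharp}
u-u^\sharp=(R^*\ot1)\bigl(1_X\ot(u^*\ot1_X)\Delta_H\bigr),
\end{equation}
so $\|u-u^\sharp\|_2=\dft(u)$. We call $u$ {\it exact} if $\dft(u)=0$. This is Ocneanu's biunitarity, and it means that the $u^{[k]}$ commute with TL morphisms.

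(4) The product of connections $J,H$ is $JH$ with $u_{JH}=(1_J\ot u_H)(u_J\ot1_H)$. We have
\begin{equation}\label{add}
\Delta_{JH}=(1_J\ot u_H^{[2]})(\Delta_J\ot1_H)+1_J\ot\Delta_H.
\end{equation}
Rotating $u_H$ by $180^\circ$ gives a connection on $\bar H$ with the same defect.

(5) For $G:X^kH\to HX^k$ define an operator on $\Hom(\one,X^k)$ by $\Phi_G(\gamma)=\Tr^l_H(G(\gamma\ot1_H))$. Then $\|\Phi_G\|\le\|G\|$, and $\Phi$ reverses products. The entries $G_{\beta\alpha}$ of $G$ are indexed by pairs of paths. In the orthonormal basis of normalized loops,
\begin{equation}\label{coef}
\langle\Phi_G\alpha,\beta\rangle=\Trace(G_{\beta\alpha})/d(H).
\end{equation}

\begin{df}
A sequence of connections $(H_i,u_i)$ is {\it regular} if $\dft(u_i)\to0$ and, for every $k\ge0$, the operators $\Phi_{u_i^{[k]}}$ converge to the orthogonal projection onto the TL morphisms in $\Hom(\one,X^k)$.
\end{df}

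\begin{prop}\label{square}
If a commuting square subfactor with first vertical graph $\Lambda$ has TLJ standard invariant, then $\Lambda$ has a regular sequence.
\end{prop}

\begin{proof}
The product of the biunitary connection of the square and its reflection is an exact connection $\pi$ on $\Lambda$. Each $\Phi_{\pi^{[k]}}$ has the form $\Phi^*\Phi$ with $\Phi$ a contraction. Its fixed vectors are the flat elements, and by Ocneanu's compactness theorem these form the standard invariant (see \cite{EK} and \cite[Section 2.11]{J3}). Hence the powers of $\pi$ are a regular sequence.
\end{proof}

\section{Deformation of connections}

From now on we fix a regular sequence $(H_i,u_i)$. After passing to multiples we may assume $d(H_i)\ge i$. Let $(\bM,\tau)$ be the ultraproduct of the algebras $B(H_i)$ of all operators on $H_i$, with the traces $\Trace/d(H_i)$. The gradings give projections $p_{vw}\in\bM$, which span an algebra $D$. By (\ref{coef}) with $k=0$, we have $\tau(p_{vw})=2\mu_v\mu_w$ for $v,w$ of equal parity.

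A morphism $YH_iZ\to Y'H_iZ'$ is a matrix with entries in the corners $p_{v'w'}B(H_i)p_{vw}$. We allow in the same way entries in any finite von Neumann algebra containing $(D,\tau)$, and write $H$ in place of $H_i$. All the operations of Section 2 make sense, and conditional expectations are applied entrywise. The $u_i$ define an exact connection $\bu:XH\to HX$. Let $\A_0\subset\bM$ be generated by $D$ and the entries of $\bu$.

\begin{df}
A {\it covariant system} $\F$ is a family of weakly closed spaces of morphisms $X^aHX^b\to X^{a'}HX^{b'}$ with the following properties. It contains $\bu$ and the TL morphisms on both sides of $H$. It is closed under composition, adjoints and adding strands on either side. For $F\in\F$, the morphism $E_D(F)$ is a sum of terms $S\ot1_H\ot S'$ with $S,S'$ TL morphisms.
\end{df}

The system $\F_0$ generated by $\bu$ is covariant. Indeed, by exactness its elements are obtained from the $\bu^{[k]}$ by attaching TL morphisms on both sides. By (\ref{coef}) and regularity, $E_D(\bu^{[k]})=\frac12\sum_\gamma\gamma^*\ot1_H\ot\gamma$, where $\gamma$ runs over an orthonormal basis of the TL morphisms $\one\to X^k$.

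Let $\F$ be a covariant system with entries in $\A$. A {\it noise} is a morphism $c:H\to HX_2$ whose entries are $D$-valued circular elements \cite{Sh}, $*$-free from each other and from $\A$ over $D$. An entry $c'$ from $p=p_{vw}$ to $p'=p_{vw'}$ is normalized by $E_D(c'xc'^*)=\tau(xp)\tau(p)^{-1}p'$. Let $E$ be the expectation from the amalgamated free product onto $\A$. For $X_m\subset X_2X_n$, let $c_{mn}:HX_n\to HX_m$ be the corresponding component of $c\ot1_{X_n}$.

We need two preparatory lemmas.

\begin{lm}\label{noise}
The system $\tilde\F$ generated by $\F$ and $c$ is covariant. For $y\in\F$ with source and target of the appropriate form,
$$E(c_{mn}yc_{mn}^*)=d_n^{-1}\Tr^r_{HX_n}(y)\ot1_{HX_m},\qquad
E(c_{mn}^*yc_{mn})=d_n^{-1}\Tr^r_{HX_m}(y)\ot1_{HX_n},$$
and all other covariances of the $c_{mn}$ and their adjoints vanish on $\F$.
\end{lm}

\begin{proof}
If $E_D(y)=S\ot1_H\ot S'$, the normalization and traciality give
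$$E(cyc^*)=S\ot1_{HX_2}\ot S',\qquad E(c^*yc)=S\ot1_H\ot\Tr^l_{X_2}(S'),\qquad E(cyc)=0.$$
The expectation of a word in $\F$, $c$ and $c^*$ is a sum over non-crossing pairings of iterations of these formulas. So $E(\tilde\F)\subset\F$, and $\tilde\F$ is covariant. If the right strands of $y$ go from $X_{n'}$ to $X_n$, then $S'=0$ for $n\ne n'$, while $E_D(y)=d_n^{-1}\Tr^r_{HX_n}(y)\ot1$ for $n=n'$. This gives the stated covariances.
\end{proof}

The next lemma cables an approximate connection along the Jones--Wenzl projections. It is essential that the constant does not depend on $n$.

\begin{lm}\label{cable}
Let $u:XH\to HX$ be a unitary in $\F$. There are unitaries $\sigma_n:X_nH\to HX_n$ in $\F$, with $\sigma_0=1$ and $\sigma_1=u$, such that
$$s_n=(\sigma_n\ot1_X)(1_{X_n}\ot u)\quad\text{and}\quad s_n^\flat=\sigma_{n+1}\oplus\sigma_{n-1}$$
satisfy $\|s_n-s_n^\flat\|_2\le Cd_n^{1/2}\dft(u)$ for all $n\ge1$.
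\end{lm}

\begin{proof}
Let $V_n^+:X_{n+1}\to X_nX$ be the inclusion. The isometry $X_n\to X_{n+1}X$ is
$$V_{n+1}^-=(d_n/d_{n+1})^{1/2}(V_n^{+*}\ot1_X)(1_{X_n}\ot R).$$
Suppose $\sigma_n$ is defined, and put $s^\pm=V_n^{\pm*}s_nV_n^\pm$ and $\e_n=\|s_nV_n^--V_n^-\sigma_{n-1}\|_2$, with $\e_0=0$. The endomorphism algebras of $\F$ are finite, so by cancellation the polar part of $s^+$ extends to a unitary $\sigma_{n+1}\in\F$.

The two diagonal corners of a unitary have the same singular values in $[0,1)$, with the same multiplicities. Therefore
$$\|s_nV_n^+-V_n^+\sigma_{n+1}\|_2^2=2\Tr(1-|s^+|)=2\Tr(1-|s^-|)\le\e_n^2.$$
Likewise $Z=\sigma_{n+1}V_n^{+*}-V_n^{+*}s_n$ has $\|Z\|_2\le\e_n$, and $\|Z\|\le2$. Now
$$s_{n+1}V_{n+1}^-=(d_n/d_{n+1})^{1/2}\bigl((V_n^{+*}s_n+Z)\ot1_X\bigr)\bigl(1_{X_n}\ot(1_X\ot u)(R\ot1_H)\bigr),$$
and $(1_X\ot u)(R\ot1_H)=(u^*\ot1_X)(1_H\ot R+\Delta_H)$. The term $1_H\ot R$ gives $V_{n+1}^-\sigma_n$ plus a multiple of $Zu^*$ with one strand bent. Hence
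$$\e_{n+1}\le(d_n/d_{n+1})^{1/2}\bigl(\e_n+3d_n^{1/2}\dft(u)\bigr).$$
Thus $d_{n+1}^{-1/2}\e_{n+1}\le q\,(d_n^{-1/2}\e_n+3\dft(u))$. Since $q<1$, the lemma follows.
\end{proof}

Put $r=R\ot1_H$. To first order, replacing an exact $u$ by $ue^{i\xi}$ preserves exactness if $(\rho_u(\xi)+1_X\ot\xi)r=0$. We solve this equation approximately.

\begin{prop}\label{mode}
Let $u\in\F$ be as in Lemma \ref{cable} and $L\ge1$. There is a self-adjoint $\xi\in\End(XH)$ in $\tilde\F$ such that

{\rm (a)} $E(\xi)=0$, $E(\xi^2)=1$ and $\Tr^l_X\xi=0$;

{\rm (b)} on each parity, $\xi$ is a standard semicircular element, free from $\F\cap\End(XH)$;

{\rm (c)} $\|(\rho_u(\xi)+1_X\ot\xi)r\|_2\le C(L^{-1/2}+\dft(u))$.
\end{prop}

\begin{proof}
Put $\hat c_{mn}=\sigma_m^*c_{mn}\sigma_n:X_nH\to X_mH$. Its covariances are those of Lemma \ref{noise}, with $HX_n$ and $HX_m$ replaced by $X_nH$ and $X_mH$. In particular they do not depend on $u$. With $R_n$ denoting $n$ nested cups, define
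$$\zeta_n=(R_{n+1}^*\ot1_{XH})(1_{X^{n+1}}\ot\hat c_{n+2,n})(1_X\ot R_n\ot1_H)\in\End(XH).$$
Equivalently, $(1_X\ot\zeta_n)r=\Tr^l_{X^n}\hat c_{n+2,n}$. The two free strands leave $X_{n+2}$ side by side, so $\Tr^l_X\zeta_n=0$.

For $y\in\F\cap\End(XH)$, the morphism $\Tr^r_Hy$ is the normalized trace ${\rm tr}(y)$ of $y$ on each parity. Since $\Tr^l_{X^{n+1}}f_{n+2}=d_{n+2}/\delta$, we get
$$E(\zeta_ny\zeta_n^*)=\frac{d_{n+2}}{\delta d_n}\,{\rm tr}(y).$$
Also $E(\zeta_n^*y\zeta_n)$ is a TL endomorphism of $X$, so it has the same value by traciality. All other covariances vanish. In particular $\|\zeta_n\|_2^2=d_{n+2}/d_n$. Set
$$\zeta=\kappa\sum_{n=1}^L(-1)^n\zeta_n,\qquad \xi=\zeta+\zeta^*,$$
where $\kappa\le CL^{-1/2}$ is chosen so that $E(\xi^2)=1$. Then $\xi$ is operator-valued semicircular, with covariance ${\rm tr}$ on $\F\cap\End(XH)$. This proves (a) and (b).

We prove (c) first for $u=\bu$. Define $\Theta$ on $\End(XH)$ by $\rho_u(y)r=(1_X\ot\Theta y)r$. By exactness, $\Theta$ is an isometry and $r^*\rho_u(y)=r^*(1_X\ot\Theta^{-1}y)$; in diagrams, $\Theta^{\pm1}$ move the two legs of $y$ around it in opposite directions. So the left side of (c) is at most $2\|\Theta\zeta+\zeta\|_2$.

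We have $\rho_u(\zeta_n)r=\Tr^l_{X^{n+1}}\rho_u(\hat c_{n+2,n})$ and
\begin{equation}\label{rhoc}
\rho_u(\hat c_{n+2,n})=s_{n+2}^*(c_{n+2,n}\ot1_X)s_n.
\end{equation}
Here $s_n=s_n^\flat$, as $u$ is exact. So (\ref{rhoc}) is $\hat c_{n+3,n+1}$ plus a combination of other $\hat c_{m'n'}$ with $n'=n\pm1$, with universal TL coefficients. Thus $\Theta\zeta_n-\zeta_{n+1}$ is orthogonal to $\zeta_{n+1}$, and
$$\|\Theta\zeta_n-\zeta_{n+1}\|_2^2=d_{n+2}/d_n-d_{n+3}/d_{n+1}\le Cq^{2n}.$$
Telescoping gives $\|\Theta\zeta+\zeta\|_2\le C\kappa$.

For general $u$, define $\rho^\flat(\zeta_n)$ and $\rho^\flat(\xi)$ by replacing $s$ with $s^\flat$ in (\ref{rhoc}). Then $(\rho^\flat(\xi)+1_X\ot\xi)r$ is the same universal expression in the $\hat c_{mn}$ and their adjoints as before. So it has the same norm, at most $CL^{-1/2}$.

It remains to estimate $\rho_u(\zeta_n)-\rho^\flat(\zeta_n)$. This is a sum of two terms
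$$(R_{n+1}^*\ot1)\bigl(1_{X^{n+1}}\ot F^*(c_{n+2,n}\ot1_X)G\bigr)\beta,\qquad\beta=1_X\ot R_n\ot1_{XH},$$
with $F,G\in\F$, where one of $F,G$ is unitary and the other is of the form $s-s^\flat$. Put $y=G\beta\beta^*G^*$. Since $\Tr^r_H(G^*G)$ is a TL endomorphism of $X_nX$, it is at most $Cd_n^{-1}\|G\|_2^2$. Hence $\Tr^r_{HX_nX}(y)\le Cd_n^{-1}\|G\|_2^2$. By covariance, $E_D(y)\le Cd_n^{-2}\|G\|_2^2$, and the same bound holds for $E(cyc^*)$. So the term has 2-norm at most $Cd_n^{-1}\|F\|_2\|G\|_2$, which is at most $C\dft(u)$ by Lemma \ref{cable}.

By Lemma \ref{noise}, the terms for $n$ and $n'$ are orthogonal when $|n-n'|>2$. Therefore $\|\rho_u(\xi)-\rho^\flat(\xi)\|_2\le C\dft(u)$.
\end{proof}

We can now state the main result of this section.

\begin{thm}\label{deform}
Let $0<T\le1$ and $\e>0$. There are an algebra $\A$, obtained from $\A_0$ by adjoining finitely many noises, and elements $g,\Xi\in\End(XH)$ of the resulting covariant system, with $g$ unitary and $\Xi$ self-adjoint, such that

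{\rm (1)} $\dft(\bu g)<\e$;

{\rm (2)} $\|\Xi\|\le2\sqrt T$ and $\|g-1-i\Xi\|\le CT$;

{\rm (3)} $E_0(\Xi)=0$, $E_0(\Xi^2)=T$ and $\Tr^l_X\Xi=0$, where $E_0$ is the expectation onto $\A_0$.
\end{thm}

\begin{proof}
Let $t=T/k$ and $g_0=1$. For $j=1,\dots,k$, adjoin a new noise, let $\xi_j$ be given by Proposition \ref{mode} for $\bu g_{j-1}$, and put $g_j=g_{j-1}e^{i\sqrt t\xi_j}$. Set $g=g_k$ and $\Xi=\sqrt t\sum\xi_j$. Then (3) follows from (a).

By (b), the $\xi_j$ are free standard semicircular elements on each parity, so $\|\Xi\|\le2\sqrt T$. The inequality of Biane and Speicher \cite[Theorem 3.2.1]{BS} says that $\|\sum a_j\xi_j\|^2\le8\sum\|a_j\|^2$ if $a_j$ is in the algebra generated by $\xi_1,\dots,\xi_{j-1}$. Taking $a_j=g_{j-1}$ gives $\|g_j-1\|\le C\sqrt T$. Taking $a_j=g_{j-1}-1$ then gives (2).

For (1), write $u=\bu g_{j-1}$, $A=\rho_u(\xi_j)$, $B=1_X\ot\xi_j$ and $r'=u^{[2]*}(1_H\ot R)$. Then $\dft(u)=\|r-r'\|_2$, and
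$$\dft(\bu g_j)=\|e^{i\sqrt tB}r-e^{-i\sqrt tA}r'\|_2.$$
We have $\|A\|,\|B\|\le2$, $E(A)=E(B)=0$ and $E(A^2)=E(B^2)=1$. Expanding the exponentials and using (c),
\begin{align*}
\dft(\bu g_j)^2&\le(1-t)\dft(u)^2+t\|Br+Ar'\|_2^2+Ct^{3/2}\\
&\le(1+Ct)\dft(u)^2+Ct/L+Ct^{3/2}.
\end{align*}
Since $\dft(\bu)=0$, we obtain $\dft(\bu g)^2\le C(1/L+\sqrt t)$. Take $L$ and $k$ large.
\end{proof}

\section{Applications to spectral gap}

For connections $J,H$ and $z\in\End(JH)$, define elements of $\End(JXH)$ by
$$a(z)=u_J(1_X\ot z)u_J^*,\qquad b(z)=\rho_{u_H}(z),\qquad\partial z=b(z)-a(z).$$
Thus $\partial z=0$ means that $z$ commutes with the connection $JH$.

\begin{thm}\label{gap}
Given finitely many connections $J$ and $\e>0$, there is a connection $(H,u)$ with the following properties.

{\rm (1)} $\dft(u)<\e$, $d(H)>1/\e$, and $H_{vw}\neq0$ whenever $v,w$ have equal parity.

{\rm (2)} For $j\le1/\e$ and $x\in\End(X^j)$, the morphism $\Tr^r_H(u^{[j]*}(1_H\ot x)u^{[j]})$ is within $\e\|x\|_2$ of a TL morphism.

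{\rm (3)} For each $J$ and each $z\in\End(JH)$ with $\Tr^r_Hz=0$,
$$\|z\|_2\le C\bigl(\|\partial z\|_2+\|\Delta_Jz\|_2+\|\Delta_Jz^*\|_2\bigr)+\e\|z\|.$$
\end{thm}

The connection will be a finite dimensional model of $\bu g$. The proof is organized as follows.
$$\text{Theorem \ref{gap}}\Leftarrow\left\{
\begin{array}{l}
\text{the deformation (Theorem \ref{deform})}\\
\text{few vectors are almost invariant under $\bu$ (Lemmas \ref{drift} and \ref{slow})}\\
\text{the noise can be made free from these vectors (Lemma \ref{random})}
\end{array}\right.$$

On $\Hom(\one,X^k)$, let $P_m$ be the isotypic projection of $X_m$ and $P_{\le m}=\sum_{j\le m}P_j$. Define an isometry by $\Omega\gamma=\delta^{-1/2}(1_X\ot\gamma\ot1_X)R$.

\begin{lm}\label{drift}
There is $\theta_0<1$, depending only on $\Lambda$, such that $\|P_{\le m}\Omega^k\gamma\|_2=O(\theta_0^k)$ for every $m$ and every $\gamma$ orthogonal to the TL morphisms.
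\end{lm}

\begin{proof}
First let $\gamma\in\Hom(\one,X_m)$ be a unit vector orthogonal to the TL morphisms. Let $p_+,p_0,p_-$ be the squared norms of $P_{m+2}\Omega\gamma$, $P_m\Omega\gamma$ and $P_{m-2}\Omega\gamma$. We claim that $p_+-p_-\ge1/C$.

If $m=0$, then $p_-=0$ and $p_0\le(\delta'/\delta)^2$. Here $\delta'<\delta$ is the largest modulus of an eigenvalue of $\Lambda$ other than $\pm\delta$.

If $m\ge1$, let $Q_l,Q_r\in\End(XX_mX)$ project $XX_m$, respectively $X_mX$, onto $X_{m-1}$. Taking partial traces,
$$\|Q_l\Omega\gamma\|_2^2=\|Q_r\Omega\gamma\|_2^2=d_{m-1}/(\delta d_m).$$
Both projections equal 1 on the component $X_{m-2}$. On the two dimensional multiplicity space of $X_m$ they project onto the images of $R\ot1$ and $1\ot R$. These vectors have squared norm $d_m/d_{m-1}$. Their inner product is the coefficient $\pm1/d_{m-1}$ of the product of cup-caps $e_1\cdots e_{m-1}$ in $f_m$. Hence $Q_l+Q_r\ge(1-1/d_m)(2P_{m-2}+P_m)$, and
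$$2p_-+p_0\le\frac{2d_{m-1}}{\delta(d_m-1)}\le\frac2\delta.$$
So $p_+-p_-\ge1-2/\delta$, which proves the claim.

Put $\mathsf N=\sum mP_m$. By the claim there are $s<1$ and $\theta_0<1$ with $\|s^{\mathsf N}\Omega\gamma\|_2\le\theta_0\|s^{\mathsf N}\gamma\|_2$ for these $\gamma$. Decomposing $X^k$ by TL isometries extends this to every $\gamma$ orthogonal to the TL morphisms. As $\Omega$ preserves this orthogonality, we can iterate.
\end{proof}

Fix $\theta<1$ with $\theta>\max(\theta_0,2/\delta)$. Let $\e_0>0$ be so small that $\nu=1+\sqrt\delta\,\e_0$ satisfies $\nu^2\max(\theta_0,2/\delta)<\theta$. For a connection $J$, let $e\in\End(J)$ be the spectral projection of $|\Delta_J|$ for $[0,\e_0]$. The adjoints of $a$ and $b$ are
$$a^*(y)=\Tr^l_X(u_J^*yu_J),\qquad b^*(y)=\Tr^r_X(u_Hyu_H^*).$$
On $e\End(JH)e$ we define a self-adjoint contraction
$$\Psi(z)=(2\delta)^{-1}e\,(a^*b+b^*a)(z)\,e,\qquad\text{so that}\qquad\|\partial z\|_2^2=2\delta\langle(1-\Psi)z,z\rangle.$$
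We write $\Psi_i$ for this operator when $H=H_i$. We keep $\Psi$ for the one given by $\bu$, acting on matrices with entries in $L^2(\bM)$.

\begin{lm}\label{slow}
{\rm (1)} The spectral subspace of $\Psi_i$ for $[\theta,1]$ has dimension $o(d(H_i)^2)$.

{\rm (2)} If $x$ is in the spectral subspace of $\Psi$ for $[\theta,1]$ and $\Tr^r_Hx=0$, then the entries of $x$ are orthogonal to $\A_0$.
\end{lm}

\begin{proof}
For $G=(1_J\ot u_H)(eu_Je\ot1_H)$ we have
$$e\,a^*b(z)\,e=\Tr^l_X(G^*(z\ot1_X)G).$$
Bending the strands gives the same formula for $e\,b^*a(z)\,e$, with $G$ replaced by $G^\sharp=(1_J\ot u_H^\sharp)(eu_J^\sharp e\ot1_H)$. By (\ref{sharp}), $\|eu_J^\sharp e\|\le\nu$. So the $k$-th power of the operator is an average of maps
\begin{equation}\label{word}
z\mapsto\delta^{-k}\Tr^l_{X^k}(G^*(z\ot1)G),\qquad G=(1_J\ot G_H)(G_J\ot1_H).
\end{equation}
Here $G_J:X^kJ\to JX^k$ has norm at most $\nu^k$, and $G_H$ is a product of $k$ factors $u_H$ or $u_H^\sharp$.

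(1) The trace of the linear map (\ref{word}) is $\delta^{-k}\sum|\Trace G_{\beta\alpha}|^2$, summed over loops $\alpha,\beta$. By (\ref{coef}) this is
$$\delta^{-k}d(J)^2d(H_i)^2\|\Phi_{G_H}\Phi_{G_J}\|_{HS}^2.$$
Since $\|u_i-u_i^\sharp\|_2\to0$, the operator $\Phi_{G_H}$ tends to the projection onto the TL morphisms, whose rank is at most $2^{k+1}$. Hence
$$\limsup_id(H_i)^{-2}\Trace(\Psi_i^k)\le2d(J)^2(2\nu^2/\delta)^k.$$
Divide by $\theta^k$ and let $k\to\infty$ through even integers.

(2) Now $G_H=\bu^{[k]}$. Let $\A_0^{(m)}$ be the span of the entries of the restriction of $\bu^{[m]}$ to $X_mH$. By exactness these spaces span a dense subspace of $\A_0$, and by covariance they are mutually orthogonal.

For $\gamma\in\Hom(\one,X^m)$ put $x_\gamma=(1_H\ot\gamma^*)\bu^{[m]}$. Then $\|x_\gamma\|_2=\|\gamma\|_2$, and $x_{P_j\gamma}$ has entries in $\A_0^{(j)}$. By exactness, bending the output strand of $\rho_\bu(x_\gamma)$ to the left gives $\sqrt\delta\,x_{\Omega\gamma}$.

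The elements of $e\End(JH)e$ with entries in $\A_0$ are densely spanned by two kinds of elements. The first kind lies in $\End(J)\ot1_H$ and is orthogonal to $x$ by assumption. An element $z$ of the second kind has entries which are combinations of entries of finitely many $x_\gamma$, with $\gamma$ orthogonal to the TL morphisms. Say these entries lie in $\bigoplus_{j\le m}\A_0^{(j)}$.

By (\ref{word}), $\langle\Psi^kz,z\rangle$ is an average of numbers $\delta^{-k}\langle\rho_\bu^k(z),G_J(1\ot z)G_J^*\rangle$. The second vector has entries in $\bigoplus_{j\le m}\A_0^{(j)}$ and norm $O(\nu^{2k}\delta^{k/2})$. By Lemma \ref{drift}, the part of the first vector with entries in this space has norm $O(\delta^{k/2}\theta_0^k)$. So the spectral measure of $z$ is supported in $[-\nu^2\theta_0,\nu^2\theta_0]$, and $z$ is orthogonal to $x$.
\end{proof}

Given subspaces $W_i\subset B(H_i)$, let ${\bf W}$ be the set of $z\in L^2(\bM)$ with the following property. For each $\eta>0$ there is $(z_i)\in\bM$ within $\eta$ of $z$ such that $\lim_\omega{\rm dist}_2(z_i,W_i)<\eta$.

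\begin{lm}\label{random}
Suppose $\dim W_i=o(d(H_i)^2)$, and let $\A$ be as in Theorem \ref{deform}. There is a trace preserving embedding $\A\subset\bM$, identical on $\A_0$, such that
$$\langle xzy,z'\rangle=\langle E_0(x)zE_0(y),z'\rangle$$
for all $x,y\in\A$ and all $z,z'\in{\bf W}$ orthogonal to $\A_0$.
\end{lm}

\begin{proof}
We may assume $1\in W_i$. Write $\A=\A_0*_D{\cal B}$, where ${\cal B}$ is generated by the noises. Model the entries of the noises by independent complex Gaussian matrices $(H_i)_{vw}\to(H_i)_{vw'}$, with entries of variance $1/\dim(H_i)_{vw}$. Truncate their singular values at a large constant. This is a contraction for the Hilbert--Schmidt norm, and it has no effect outside a set of exponentially small probability.

Let $x,y$ be $*$-monomials in these matrices, the entries of $u_i$ and the $p_{vw}$. Put $F_i(z,z')=\tau(xzyz'^*)$. Gaussian matrices are asymptotically free over $D$ from bounded deterministic ones \cite{BG}. So for $(z_i),(z_i')\in\bM$, the mean of $F_i(z_i,z_i')$ tends along $\omega$ to the corresponding moment in $\bM*_D{\cal B}$.

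Fix $\eta>0$ and $\ell<\infty$. If $\|z\|,\|z'\|\le\ell$, Gaussian concentration shows that $F_i(z,z')$ deviates from its mean by more than $\eta$ with probability at most $4\exp(-\kappa\,d(H_i)^2)$, where $\kappa>0$ depends only on $x,y,\eta,\ell$. On the other hand, the set of $z$ with $\|z\|\le\ell$, $\|z\|_2\le1$ and ${\rm dist}_2(z,W_i)\le\eta$ has a $4\eta$-net of cardinality $\exp(o(d(H_i)^2))$. By the Borel--Cantelli lemma, almost surely $F_i$ is eventually within $O(\eta)$ of its mean on all pairs from this set. The implied constant depends only on $x,y$.

Choose a sample for which this holds for all $x,y$ and all rational $\eta,\ell$. Taking $z=z'=1$, we get an embedding of $\A$. For $z,z'\in{\bf W}$, the number $\langle xzy,z'\rangle$ is the same as in $\bM*_D{\cal B}=\bM*_{\A_0}\A$. There the asserted formula follows from freeness over $\A_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
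The constants $\e_0$ and $T$ will be fixed below, depending only on $\Lambda$. Until then, $C$ does not depend on them. Take $g,\Xi$ from Theorem \ref{deform} with $\dft(\bu g)<\e'$, where $\e'$ is a small multiple of $\e$. Let $W_i$ be spanned by the entries of the subspaces in Lemma \ref{slow} (1), for all the given $J$. Embed $\A$ by Lemma \ref{random}, and lift $g$ to unitaries $g_i$. We show that $(H_i,u_ig_i)$ works for $\omega$-almost all $i$.

Part (1) is clear. For (2), bend $x$ into $\hat x:\one\to X^{2j}$. In the limit, the morphism under the trace is $F(1\ot\hat x)$, where $F$ lies in the covariant system. Its partial trace over $H$ depends only on $E_D(F)=\sum S\ot1_H\ot S'$. This partial trace replaces the function $S'\hat x$ on $V$ by its average over each parity class, because $\tau(p_{vw})=2\mu_v\mu_w$. So the result is a TL morphism.

For (3), we keep $a,b,\partial$ for the maps given by $\bu$, and put $\partial_gz=b(z)g-ga(z)$. The norm of $\partial_gz$ is that of the differential for $\bu g$. We claim that
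\begin{equation}\label{claim}
\sqrt T\,\|z\|_2\le C(\|\partial_gz\|_2+\e')
\end{equation}
whenever $z=eze$ has entries in $\bM$, $\|z\|\le1$ and $\Tr^r_Hz=0$.

Put $\beta=\|z\|_2$. We may assume $\|\partial_gz\|_2\le\sqrt T\beta$, and then $\|\partial z\|_2\le C\sqrt T\beta$. Take a continuous $0\le\phi\le1$ which vanishes on $[-1,\theta]$ and equals 1 on $[(1+\theta)/2,1]$. Put $x=\phi(\Psi)z$ and $y=z-x$. Then
$$\|y\|_2+\|\partial x\|_2\le C\sqrt T\beta.$$
The entries of $x$ lie in ${\bf W}$. Since $\Psi$ preserves $e\End(J)e\ot1_H$, we have $\Tr^r_Hx=0$, so these entries are orthogonal to $\A_0$ by Lemma \ref{slow} (2).

Put $\psi=i[a(x),\Xi]$. Lemma \ref{random} and Theorem \ref{deform} give
\begin{equation}\label{test}
\|\psi\|_2^2=2\delta T\|x\|_2^2,\qquad\langle\partial x,\psi\rangle=0,\qquad\|\partial_gz-\partial x-\partial y-\psi\|_2\le CT\beta.
\end{equation}
It remains to show that $\langle\partial y,\psi\rangle$ is small.

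We have $\langle a(y),\psi\rangle=\langle y,i[x,e\,a^*(\Xi)e]\rangle$, and
$$a^*(\Xi)=(1_J\ot R+\Delta_J)^*(1_{JX}\ot\Xi)(1_J\ot R+\Delta_J).$$
The term without $\Delta_J$ is $\Tr^l_X\Xi=0$, and $\|\Delta_Je\|\le\e_0$. Hence $|\langle a(y),\psi\rangle|\le C\e_0T\beta^2$.

Next, $\langle b(y),\psi\rangle$ differs from $\langle y,i[x,b^*(\Xi)]\rangle$ by at most $CT^{3/2}\beta^2$. By exactness, $b^*(\Xi)=r^*\rho_\bu(\Xi)r$. Also $\|\rho_\bu(g)(1_X\ot g)r-r\|_2=\dft(\bu g)<\e'$. Expanding $g$, and using $r^*(1_X\ot\Xi)r=0$, we see that $b^*(\Xi)$ is the sum of an element of operator norm at most $CT$ and an element of 2-norm at most $C\e'$. Therefore
$$\|[x,b^*(\Xi)]\|_2\le\|[z,b^*(\Xi)]\|_2+C\sqrt T\|y\|_2\le C(T\beta+\e').$$

Pairing the last estimate of (\ref{test}) with $\psi$, we obtain
$$\sqrt{2\delta T}\,\beta\,\|\partial_gz\|_2\ge\bigl(2\delta-C(\e_0+\sqrt T)\bigr)T\beta^2-C\sqrt T\beta\e'.$$
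We now fix $\e_0$ and $T$ so that $C(\e_0+\sqrt T)\le\delta$. This proves (\ref{claim}).

It follows that, for $\omega$-almost all $i$, (3) holds for $u_ig_i$ and all $z$ with $z=eze$. For general $z$, apply it to $eze$ and use $\|z-eze\|_2\le\e_0^{-1}(\|\Delta_Jz\|_2+\|\Delta_Jz^*\|_2)$.
\end{proof}

\section{The central sequence algebra $N^\omega\cap M'$ and non-uniqueness}

Theorem \ref{main} follows from Proposition \ref{square} and the next statement, which needs only approximate connections.

\begin{thm}\label{family}
Suppose that $\Lambda$ has a regular sequence. There are hyperfinite subfactors $N^S\subset M^S$, indexed by the infinite subsets $S\subset{\bf N}$, with the following properties.

{\rm (1)} The index is $\delta^2$ and the standard invariant is TLJ.

{\rm (2)} $(N^S)^\omega\cap(M^S)'={\bf C}$.

{\rm (3)} Each isomorphism class contains $N^S\subset M^S$ for at most countably many $S$.
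\end{thm}

Fix a small $\eta>0$, to be specified at the end. We choose connections $B_1,B_2,\dots$ inductively. Put $D_n=d(B_1)\cdots d(B_n)$, $D_0=1$ and $\e_n=2^{-n}\eta/D_{n-1}$. Let $B_n$ be given by Theorem \ref{gap} for $\e_n$ and all connections $\bar KK'$, where $K$ and $K'$ are products in increasing order, possibly empty, of distinct members of $B_1,\dots,B_{n-1}$. Then
\begin{equation}\label{sizes}
\eta_m:=\sum_{n>m}\e_n\le\eta/D_m,\qquad d(B_m)\ge D_{m-1}/\eta.
\end{equation}

Given $S$, let $(K_n,U_n)$ be the product of the $B_j$ with $j\in S$, $j\le n$. Let $\Hom(YK,Y'K)$ be the weak closure of $\bigcup_n\Hom(YK_n,Y'K_n)$ with respect to the trace, and let $E_n$ be the expectation onto the $n$-th stage. The maps $\rho_{U_n}$ are compatible, and define
$$\rho:\Hom(YK,Y'K)\to\Hom(YXK,Y'XK).$$
Fix an even vertex $*$, and let a subscript $*$ denote the component with left vertex $*$. We set
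$$N=N^S=\End(K)_*,\qquad M=M^S=\End(XK)_*,\qquad M_{j-1}=\End(X^jK)_*,$$
with the inclusions given by $\rho$.

\begin{proof}[Proof of Theorem \ref{family} (1)]
The morphisms $r_n=U_n^{[2]*}(1_{K_n}\ot R)$ are bounded, and $\|r_n-r_{n-1}\|_2\le\e_n$. So they converge to some $r_\infty\in\Hom(K,XXK)$, which intertwines the identity and $\rho^2$. At each stage, and hence in the limit, we have
$$r_\infty^*r_\infty=\delta,\qquad\rho(r_\infty^*)(1_X\ot r_\infty)=1,\qquad\Tr(r_\infty^*\rho(x)r_\infty)=\Tr(x)\quad(x\in\End(XK)).$$
The first two are the conjugate equations for $\rho$, and the third says that the associated expectation preserves the trace. So $N\subset M\subset M_1\subset\cdots$ is a Jones tower of index $\delta^2$, with Jones projections $\delta^{-1}1\ot r_\infty r_\infty^*$.

Let $j\ge0$ and let $z\in M_{j-1}$ commute with $\rho^j(N)$. Then $E_n(z)$ commutes with $\rho^j(\End(K_n)_*)$. So for large $n$,
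$$E_n(z)=U_n^{[j]*}(1_{K_n}\ot x_n)U_n^{[j]},\qquad x_n\in\End(X^j),\quad\|x_n\|\le\|z\|.$$
For $n\in S$, the element $x_{n-1}$ is the image of $x_n$ under the map in Theorem \ref{gap} (2). Hence a subsequence of $(x_n)$ converges to a TL morphism, and $z$ lies in the algebra generated by the Jones projections. For $j=0,1$ this shows that $N$ and $M$ are factors. For general $j$ it identifies the standard invariant.
\end{proof}

Both remaining assertions rest on the following global form of the spectral gap. For a connection $J$ and $z\in\End(JK)$, we write $\partial z=\rho(z)-u_J(1_X\ot z)u_J^*$.

\begin{lm}\label{global}
Let $m\ge0$, and let $J$ be the dual of a product in increasing order, possibly empty, of distinct members of $B_1,\dots,B_m$. For $z\in\End(JK)$,
$$\|z-E_mz\|_2\le C\bigl(\|\partial z\|_2+\|\Delta_{JK_m}z\|_2+\|\Delta_{JK_m}z^*\|_2+\eta_m\|z\|\bigr).$$
\end{lm}

\begin{proof}
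For $n\in S$, $n>m$, put $z_n=E_nz-E_{n-1}z$. Theorem \ref{gap} (3), applied to $JK_{n-1}$ and $B_n$, gives
$$\|z_n\|_2\le C\bigl(\|\partial z_n\|_2+\|\Delta_{JK_{n-1}}z_n\|_2+\|\Delta_{JK_{n-1}}z_n^*\|_2\bigr)+2\e_n\|z\|.$$
We take the $\ell^2$ norm over $n$ of each term.

Write $u=u_{B_n}$ and $r'=u^{[2]*}(1\ot R)$. For $y\in\End(JK_{n-1}X)$ we have $b^*(y\ot1_{B_n})=r'^*(y\ot1)r'$. Replacing $r'$ by $R\ot1$ gives an element of $\End(JK_{n-1})$, which is orthogonal to $z_n$. Since $\|r'-R\ot1\|_2\le\e_n$, it follows that
$$\|E_{n-1}\partial z_n\|_2=\|E_{n-1}\rho(z_n)\|_2\le C\e_n\|z\|.$$
The elements $\partial z_n-E_{n-1}\partial z_n$ are orthogonal to each other and to $\partial E_mz$. Thus
$$\Bigl(\sum\|\partial z_n\|_2^2\Bigr)^{1/2}\le\|\partial z\|_2+C\eta_m\|z\|.$$

By (\ref{add}), $\|\Delta_{JK_{n-1}}z_n\|_2\le\|\Delta_{JK_m}z_n\|_2+\sum_j\|\Delta_{B_j}z_n\|_2$, summed over $j\in S$ with $m<j<n$. If $\Delta$ belongs to stage $j$, the $\Delta z_n$ with $n>j$ are martingale differences of $\Delta z$. So Minkowski's inequality gives
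$$\Bigl(\sum\|\Delta_{JK_{n-1}}z_n\|_2^2\Bigr)^{1/2}\le\|\Delta_{JK_m}z\|_2+\eta_m\|z\|.$$
The same holds for $z^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family} (2)]
Let $x\in N^\omega\cap M'$ with $\|x\|\le1$, and let $m\ge\min S$. Write $K=K_mL$, where $L$ is the infinite product for $S\cap(m,\infty)$. Below, $\rho$ and $r_\infty$ refer to $L$.

Since $x$ commutes with $\End(K_m)_*$, we have $x=1_{K_m}\ot z_+$, where $z_+\in\End(L)^\omega$ is supported on the even vertices. Since the image of $x$ in $M^\omega$ commutes with $\End(XK_m)_*\cong\End(K_mX)_*$, we have $\rho(z_+)=1_X\ot z_-$, where $z_-$ is supported on the odd vertices. Then
$$(1_X\ot\rho(z_-))r_\infty=\rho^2(z_+)r_\infty=r_\infty z_+.$$
As $\|r_\infty-R\ot1\|_2\le\eta_m$, bending a strand gives $\|\rho(z_-)-1_X\ot z_+\|_2\le2\eta_m$. So $z=z_++z_-$ satisfies $\|\partial z\|_2\le2\eta_m$.

Lemma \ref{global}, applied to $L$ with $J=\one$, shows that $z$ is within $C\eta_m$ of $\End(\one)$. Hence $x$ is within $C\eta_m$ of $\End(K_m)_*$. Letting $m\to\infty$, we get $x\in N\cap M'={\bf C}$.
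\end{proof}

For (3), we mark the objects belonging to a second set $S'$ with a prime.

\begin{lm}\label{iso}
Suppose that the subfactors for $S$ and $S'$ are isomorphic. Then there are trace preserving isomorphisms $\vartheta:\Hom(YK,Y'K)\to\Hom(YK',Y'K')$, compatible with composition, adjoints and adding strands on the left, and fixing the morphisms of spaces, together with a unitary $h\in\End(XK')$ such that
$$\rho'(\vartheta(z))=h\,\vartheta(\rho(z))\,h^*\quad\text{for all }z.$$
\end{lm}

\begin{proof}
The entries of all these morphisms lie in two II$_1$ factors ${\cal N}_\pm$, one for each parity. They contain the projections $p_v$ onto the left vertices, whose traces are proportional to $\mu_v$. The factors $N$ and $M$ are amplifications of ${\cal N}_+$ and ${\cal N}_-$. The map $\rho$ consists of two bimodules $\rho_\pm$ between these factors, which are conjugate to each other by the equations for $r_\infty$. The bimodule $\rho_+$ is an amplification of the bimodule of $N\subset M$.

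An isomorphism of subfactors therefore gives isomorphisms ${\cal N}_\pm\to{\cal N}_\pm'$ carrying $\rho_+$ to a bimodule equivalent to $\rho_+'$. By uniqueness of conjugates, they do the same for $\rho_-$. After an inner perturbation they fix the $p_v$, and we apply them entrywise. The two equivalences of bimodules form $h$, which commutes with the vertex projections because $\rho$ and $\rho'$ fix them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family} (3)]
Suppose that uncountably many $S$ give subfactors isomorphic to the one for $S_0$. Lemma \ref{iso} gives unitaries $h_S$ in the separable algebra $\End(XK^{S_0})$, so two of them are within $\eta$ in 2-norm. Composing one isomorphism with the inverse of the other, we get $S\neq S'$ and $(\vartheta,h)$ as in Lemma \ref{iso} with $\|h-1\|_2<\eta$. By symmetry we may assume that there is $m\in S\setminus S'$.

Let $J=\bar K_m$ and $d=d(K_m)\le D_m$. Let $t:\one\to\bar K_mK_m$ be the cup, and put $z_0=tt^*\in\End(JK)$. Then $z_0/d$ is a projection, $\|z_0\|_2=1$, and the normalized partial traces of $z_0^2$ over $J$ and over $K$ are both 1. The same holds for $z=\vartheta(z_0)\in\End(JK')$.

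Sliding $u_J$ along the cup gives
$$u_{JK_m}(1_X\ot t)=(1_J\ot U_mU_m^{\sharp*})(t\ot1_X).$$
So $\|\partial z_0\|_2\le C\|U_m-U_m^\sharp\|_2\le C\eta$. Using the partial traces of $z^2$ and (\ref{add}), we get
$$\|\partial'z\|_2\le\|\partial z_0\|_2+2\|h-1\|_2\le C\eta,\qquad\|\Delta_{JK_m'}z\|_2\le\dft(u_J)+\dft(U_m')\le2\eta.$$
Moreover $\eta_m\|z\|\le\eta$ by (\ref{sizes}). Lemma \ref{global} for $S'$ now gives $\|z-E_m'z\|_2\le C\eta$.

On the other hand $m\notin S'$, so $d(K_m')\le D_{m-1}\le\eta d$. The positive element $E_m'z$ has normalized partial trace $1/d$ over $K_m'$. By the Pimsner--Popa inequality, $\|E_m'z\|\le d(K_m')^2/d$. Hence
$$\|E_m'z\|_2^2\le\|E_m'z\|\Tr(z)\le d(K_m')^2/d^2\le\eta^2.$$
We conclude that $1=\|z\|_2\le C\eta$. Since $C$ depends only on $\Lambda$, this is a contradiction once $\eta$ is chosen small enough.
\end{proof}

\begin{rem}
In a commuting square subfactor, the horizontal Jones projections give a non-trivial element of $N^\omega\cap M'$. So none of the subfactors in Theorem \ref{main} is itself a commuting square subfactor. For all of them the double commutant property of $N^\omega\cap M'$ holds trivially. Thus the observation at the end of \cite{K}, that this property of the smaller algebra does not imply amenability, applies already at index $4.026\ldots$.

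We have not decided at which indices a hyperfinite TLJ subfactor exists, and our proof of non-uniqueness needs a regular sequence on a finite graph. Section 3 also uses the Temperley--Lieb structure in an essential way, so the converse of Popa's theorem for an arbitrary non-amenable standard invariant is not settled here.
\end{rem}

\end{document}
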